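\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{condition}[proposition]{Condition}
\newtheorem{question}[proposition]{Question}

\newcommand{\bulsubsection}[1]{\subsection*{$\bullet$\quad #1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\s}{\overline{s}}
\newcommand{\rC}{\widetilde{C}}
\newcommand{\rH}{\widetilde{H}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\id}{\mathit{id}}
\newcommand{\cola}{\mathbf{a}}
\newcommand{\colb}{\mathbf{b}}
\newcommand{\capp}{\mathsf{p}}
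\newcommand{\capn}{\mathsf{n}}
\newcommand{\br}[1]{\langle #1 \rangle}
\DeclareMathOperator{\fchar}{char}
\DeclareMathOperator{\Ind}{Ind}

\title{Divisibility of Lee's class in every characteristic\\ and the independence of Rasmussen's invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For an integral domain $R$ and a non-zero non-unit $c \in R$, Sano defined a concordance invariant $\s_c$ from the $c$-divisibility of Lee's class. He identified it with Rasmussen's invariant $s(-;F)$ when $(R,c) = (F[h],h)$, and asked whether it always equals $s = s(-;\QQ)$. We prove that $\s_c = s$ on knots if and only if $R/cR$ is a $\QQ$-algebra. The main step is to construct, for every $n \geq 2$, a knot whose Rasmussen invariant differs from the rational one exactly in the characteristics dividing $n$. This proves the conjecture that the Rasmussen invariants over all prime fields are linearly independent. The construction also realizes the homology of any finite simplicial complex in the top quantum degree of the Khovanov homology of a knot. No computer calculation is used.
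\end{abstract}

\tableofcontents

\section{Introduction}

Rasmussen's concordance homomorphism $s$ \cite{Ras} is extracted from Lee's deformation \cite{Lee} of Khovanov homology \cite{Kh1} with rational coefficients. The same construction gives a homomorphism $s(-;F)$ for each field $F$, which depends only on the characteristic of $F$ \cite{MTV, LS}. Lipshitz and Sarkar asked whether the characteristic matters \cite[Question 6.1]{LS}.

\medskip

In \cite{Sano}, Sano placed these invariants in a larger family. Let $R$ be an integral domain and $c \in R$ a non-zero non-unit. A diagram $D$ of a link $L$ has a homology group $H_c(D;R)$, which contains Lee's class $[\alpha(D)]$. Let $k_c(D)$ be the largest $k$ such that $c^k$ divides this class modulo torsion. Sano proved that
\[
    \s_c(L) = 2k_c(D) + w(D) - r(D) + 1
\]
is a concordance invariant, where $w$ is the writhe and $r$ counts Seifert circles. He also proved that
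\[
    \s_h(K;F[h]) = s(K;F)
\]
for knots when $\fchar F \neq 2$; Sano and Sato later removed this restriction \cite{SS}. The main question of \cite{Sano} is whether $\s_c = s$ for every $(R,c)$.

Some exceptions have been found by computer. Seed found a knot with $s(K;\FF_2) \neq s(K)$ (see \cite[Remark 6.1]{LS}), and Lewark and Zibrowius found one for $\FF_3$ \cite{LZ1}. Further calculations for small primes appear in \cite{Sch, LZ2}. Sano and Sato found that the invariant for $(R,c) = (\ZZ,3)$ is not a homomorphism \cite{SS}. It is conjectured that the Rasmussen invariants over all prime fields are linearly independent (see \cite{Sch, LZ2} and the introduction of \cite{Lew}). To our knowledge, however, $s(-;\FF_p) \neq s$ has been established for only finitely many $p$.

\medskip

In this paper we give examples for all primes at once.

\begin{maintheorem} \label{thm:knots}
For every integer $n \geq 2$ there is a knot $K_n$ with the following properties.
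\begin{enumerate}
    \item For every field $F$,
    \[
        s(K_n;F) =
        \begin{cases}
            s(K_n) - 2 & \text{if $n = 0$ in $F$,}\\
            s(K_n) & \text{otherwise.}
        \end{cases}
    \]
    \item For every $(R,c)$, the equality $\s_c(K_n \# K_n) = s(K_n \# K_n)$ holds if and only if $n$ is invertible in $R/cR$.
\end{enumerate}
\end{maintheorem}

This leads to a complete answer to Sano's question.

\begin{maintheorem} \label{thm:classification}
Let $R$ be an integral domain and $c \in R$ a non-zero non-unit. Then $\s_c(K) = s(K)$ for all knots $K$ if and only if $R/cR$ is a $\QQ$-algebra.
\end{maintheorem}

It also proves the conjecture above, and determines all the values that the Rasmussen invariants can take simultaneously. Let $\mathcal{C}$ be the smooth concordance group.

\begin{maintheorem} \label{thm:independence}
The homomorphism
\[
    \mathcal{C} \longrightarrow \ZZ \oplus \bigoplus_{p \text{ prime}} \ZZ,
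    \qquad
    K \longmapsto \left( \frac{s(K)}{2},\ \Bigl( \frac{s(K;\FF_p) - s(K)}{2} \Bigr)_p \right)
\]
is surjective, even on the subgroup of topologically slice knots. In particular $s,\ s(-;\FF_2),\ s(-;\FF_3),\ s(-;\FF_5), \dots$ are linearly independent.
\end{maintheorem}

This homomorphism factors through the local equivalence group of abstract chain complexes introduced in \cite{Lew, DLS}. On that group surjectivity is known (see \cite{Lip}); the difficulty is to find knots. We find them by controlling a single quantum degree.

\begin{maintheorem} \label{thm:realization}
For every finite simplicial complex $\Delta$ there are a knot $K$ and integers $a, b$ such that $\Kh^{*,q}(K;\ZZ) = 0$ for $q > b$, and
\[
    \Kh^{a-i,\,b}(K;\ZZ) \cong \rH_i(\Delta;\ZZ) \quad \text{for all $i$}.
\]
In particular, every finitely generated abelian group is a Khovanov homology group of some knot.
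\end{maintheorem}

Under a parity condition, the pairing of this top degree with Lee's class of the mirror image reads off the coefficient of one chosen simplex in a cycle of $\Delta$. To obtain $K_n$, we take a complex with the homology of $S^2$ whose fundamental cycle covers the chosen simplex $n$ times.

\medskip

The construction combines two earlier ideas. The first is due to Gonz\'alez-Meneses, Manch\'on and Silvero \cite{GMS}: the extreme quantum degree of the Khovanov \emph{complex} of a diagram is described by the independence complex of a graph. Only bipartite circle graphs arise in this way, and Przytycki and Silvero conjectured that these give no torsion \cite{PS}. The second is due to Rozansky \cite{Roz}, and was developed in \cite{Wil, MMSW}: many full twists on an even number of strands act, in a range of degrees, as if the strands were cut and capped off. We use twisted cables to pass from bipartite circle graphs to arbitrary graphs. The degree $b$ in Theorem \ref{thm:realization} is not the extreme degree of the complex of our diagram, so there is no conflict with \cite{PS}.

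\subsection*{Outline}

Section \ref{sec:algebra} recalls the invariant $\s_c$ and computes it for knots whose homology has a simple form in the top quantum degree. Section \ref{sec:graphs} associates a link to a graph, computes its homology in the top degree, and proves the four theorems. Section \ref{sec:further} contains some consequences and questions. An elementary estimate for twisted cables is proved in the appendix.

\subsection*{Conventions}

We work in the smooth category unless stated otherwise. The orientation preserving resolution is the $0$-resolution at a positive crossing and the $1$-resolution at a negative one. The word \emph{degree} alone means quantum degree. A factor $t^a q^b$ shifts the homological degree by $a$ and the quantum degree by $b$.

\section{Khovanov homology and Lee's functional} \label{sec:algebra}

\subsection{Lee's classes and the invariant $\s_c$}

Let $R$ be an integral domain and $c \in R$. We write $C_c(D;R)$ for the Khovanov complex defined by the Frobenius algebra
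\[
    A = R[X]/(X^2 - cX), \qquad \varepsilon(1) = 0, \quad \varepsilon(X) = 1
\]
(see \cite{BN, Kh2, Sano}). Its homology is $H_c(D;R)$, and $H_c(D;R)_f$ is the quotient of the homology by its torsion submodule. Explicitly, a state with circles $0, \dots, m$ contributes the module
\[
    R[X_0, \dots, X_m]/(X_i^2 - cX_i).
\]
A merge identifies two variables. A split into circles $i, i'$ substitutes $X_i$ for the old variable and multiplies by $X_i + X_{i'} - c$.

The Seifert circles of an oriented diagram have a standard coloring by $\cola$ and $\colb$. The two circles at any crossing have different colors, and reversing the orientation exchanges the colors. \emph{Lee's cycle} is the element
\[
    \alpha(D) = \prod_{i \text{ colored } \cola} X_i \prod_{i \text{ colored } \colb} (X_i - c)
\]
of the orientation preserving state. Each orientation $o$ of the underlying diagram gives a cycle $\alpha(D,o)$ in the same way. For a non-zero non-unit $c$, put
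\[
    k_c(D) = \max \{\, k \geq 0 \mid [\alpha(D)] \in c^k H_c(D;R)_f \,\}.
\]
We use the following known results.

\begin{theorem} \label{thm:known} \
\begin{enumerate}
    \item If $c$ is invertible, the classes $[\alpha(D,o)]$ form a basis of $H_c(D;R)$. The isomorphism of a Reidemeister move sends each of them to the corresponding class, up to a sign and a power of $c$ \cite[Propositions 2.9 and 2.13]{Sano}.
    \item For a non-zero non-unit $c$, the value $\s_c = 2k_c(D) + w(D) - r(D) + 1$ is a link invariant. It does not change when the orientation of the link is reversed \cite[Section 3.1]{Sano}.
    \item $\s_h(K;F[h]) = s(K;F)$ for every knot $K$ and every field $F$ \cite[Theorem 3]{Sano}, \cite[Theorem 2]{SS}.
\end{enumerate}
\end{theorem}

\subsection{The reduced complex and Lee's functional}

From now on every diagram has a marked point, and in each state the circle through it has index $0$. The \emph{reduced complex} is
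\[
    \rC(D) = C_h(D;\ZZ[h]) / (X_0 - h),
\]
and its homology is denoted $\rH(D)$. The complex is free over $\ZZ[h]$ on the square-free monomials in the variables of the unmarked circles. We call these monomials \emph{generators}. Both $h$ and $X_i$ have degree $-2$. In a state $u$ with $m$ unmarked circles and $|u|$ $1$-resolutions, the generator $1$ has bidegree
\[
    (\,|u| - n^-,\ \ m + |u| + n^+ - 2n^-\,),
\]
where $n^\pm$ are the numbers of positive and negative crossings. The differential preserves the quantum degree. We write $\rH^{*,q}(D)$ for the homology in quantum degree $q$.

\begin{definition}
\emph{Lee's functional} $\lambda_D \colon \rC(D) \to \ZZ[h]$ vanishes outside the orientation preserving state. On that state it is the $\ZZ[h]$-algebra homomorphism
\[
    X_i \longmapsto
    \begin{cases}
        h & \text{if circle $i$ has the color of the marked circle,}\\
        0 & \text{otherwise.}
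    \end{cases}
\]
We write $\ell_D \colon \rC(D) \to \ZZ$ for $\lambda_D$ followed by the substitution $h = 1$.
\end{definition}

Every edge of the cube that enters the orientation preserving state is a split into circles $i, i'$ of different colors, and $\lambda_D(X_i + X_{i'} - h) = 0$. Hence $\lambda_D$ is a chain map. On an element $z$ of degree $q$,
\begin{equation} \label{eq:homogeneous}
    \lambda_D(z) = \ell_D(z)\, h^{(w(D) + r(D) - 1 - q)/2}.
\end{equation}

\begin{lemma} \label{lem:invariance}
If $D$ and $D'$ represent isotopic pointed oriented links, there is a bigraded isomorphism $\rho \colon \rH(D) \to \rH(D')$ with $\ell_{D'} \circ \rho = \pm \ell_D$.
\end{lemma}

\begin{proof}
Both $\rC(D)$ and $\lambda_D$ depend only on the diagram in $S^2$. So it suffices to treat a Reidemeister move away from the marked point. Its homotopy equivalence is linear over $X_0$, and therefore descends to the reduced complexes.

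Reversing the orientation does not change $\lambda_D$, so we may assume that the marked circle is colored $\cola$. Invert $h$. The complex $C_h$ then splits into the eigenspaces of $X_0$. By Theorem \ref{thm:known}(1), the reduced homology has a basis consisting of those $[\alpha(D,o)]$ for which the marked circle is colored $\cola$. The functional $\lambda_D$ sends $\alpha(D)$ to $\pm h^{r(D)}$ and the other Lee cycles to zero. Theorem \ref{thm:known}(1) now gives $\lambda_{D'} \circ \rho = \pm h^a \lambda_D$ for some $a \in \ZZ$.
\end{proof}

The reduced complex determines all the complexes $C_c(D;R)$. This is due to Naot \cite{Naot}; we include the short proof because we need the explicit map. Put
\[
    G = 2X - c \in A, \qquad \text{so that} \qquad G^2 = c^2, \quad GX = cX.
\]

\begin{lemma} \label{lem:naot}
Regard $A$ as a $\ZZ[h]$-algebra by $h \mapsto G$. Then $C_c(D;R) \cong \rC(D) \otimes_{\ZZ[h]} A$. If $c \neq 0$ and $D$ is a knot diagram whose marked circle is colored $\cola$, then $\lambda_D \otimes A$ induces an injection $H_c(D;R)_f \to A$ that sends $[\alpha(D)]$ to $\pm c^{r(D)-1} X$.
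\end{lemma}

\begin{proof}
Let $X \in A$ act on $C_c(D;R)$ as $X_0$, and put $Y_i = X_i + X_0 - c$. The square-free monomials in the $Y_i$ with $i \neq 0$ form an $A$-basis. Moreover
\[
    Y_0 = G, \qquad Y_i^2 = G Y_i, \qquad X_i + X_{i'} - c = Y_i + Y_{i'} - G.
\]
So in the variables $Y_i$, merges and splits are those of $\rC(D)$ with $h$ replaced by $G$. This gives the isomorphism.

The map $\lambda_D \otimes A$ sends $X_i$ to $X$ on the circles colored $\cola$, and to $c - X$ on the others. So it sends the two Lee cycles to $\pm c^{r(D)-1} X$ and $\pm c^{r(D)-1}(X - c)$. By Theorem \ref{thm:known}(1), it is injective on homology after inverting $c$. Since $A$ is torsion-free, its kernel on $H_c(D;R)$ is exactly the torsion submodule.
\end{proof}

\subsection{Computing $\s_c$ from the top degree}

\begin{definition}
Let $j \in \ZZ$ and $n \geq 1$. An oriented link diagram $D$ has \emph{type $(j,n)$} if:
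\begin{enumerate}
    \item[(T1)] $\rH^{*,q}(D) = 0$ for $q > j$;
    \item[(T2)] $\rH^{*,j}(D) \cong \ZZ$, and $\ell_D$ takes the value $\pm n$ on a generator of this group;
    \item[(T3)] $\ell_D$ takes the value $1$ on some class in $\rH^{*,j-2}(D)$.
\end{enumerate}
\end{definition}

For such a diagram, $e = (w(D) + r(D) - 1 - j)/2$ is a non-negative integer by \eqref{eq:homogeneous}.

\begin{lemma} \label{lem:ideal}
If $D$ has type $(j,n)$, then $\lambda_D$ is chain homotopic over $\ZZ[h]$ to a map with values in the ideal $h^e(n,h)$, and $\lambda_D(\rH(D)) = h^e(n,h)$.
\end{lemma}

\begin{proof}
The generators of degree greater than $j$ span a $\ZZ[h]$-subcomplex $C' \subset \rC(D)$. The quotient $C'/hC'$ is the part of $\rC(D)/h\rC(D)$ in degrees greater than $j$, which is acyclic by (T1). By descending induction on the degree, $C'$ is acyclic. All the complexes are bounded and free, so the projection to $C'' = \rC(D)/C'$ is a graded homotopy equivalence. We transport $\lambda_D$ to a map $\lambda''$ on $C''$.

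The degree $j$ part of $C''$ is a finite complex of free abelian groups with homology $\ZZ$, so it is homotopy equivalent to $\ZZ$. By (T2), the restriction of $\lambda''$ to it has the form $h^e(n\xi + \eta \circ d)$ for some integer valued cochains $\xi$ and $\eta$. Extend $\eta$ to a $\ZZ[h]$-linear map that vanishes on the generators of lower degree. Then $\lambda'' - h^e \eta \circ d$ is homogeneous and sends the generators of degree $j$ into $nh^e\ZZ$. By homogeneity it sends the remaining generators into $h^{e+1}\ZZ[h]$.

This proves the first claim and one inclusion of the second. The other inclusion follows from (T2), (T3) and \eqref{eq:homogeneous}.
\end{proof}

\begin{proposition} \label{prop:formula}
Let $K$ be the connected sum of knots having diagrams of types $(j_1,n_1), \dots, (j_m,n_m)$. Then for every integral domain $R$ and non-zero non-unit $c$,
\[
    \s_c(K) = j_1 + \dots + j_m - 2\delta,
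\]
where $\delta$ is the least non-negative integer such that $c^\delta X$ lies in the ideal $I = \prod_i (n_i, G)$ of $A$.
\end{proposition}

\begin{proof}
The integer $\delta$ exists because $c^m X = G^m X \in I$. Let $D$ be the connected sum of the diagrams at their marked points. By Theorem \ref{thm:known}(2), we may assume that its marked circle is colored $\cola$. Write $w = w(D)$, $r = r(D)$ and $e = (w + r - 1 - \sum j_i)/2$.

The complex $\rC(D)$ and the map $\lambda_D$ are the tensor products of those of the summands, and $w$ and $r - 1$ are additive. So both conclusions of Lemma \ref{lem:ideal} hold for $D$, with the ideal $h^e \prod_i (n_i,h)$. After tensoring with $A$, the first conclusion shows that the image of $H_c(D;R)$ in $A$ is contained in $G^e I$. The second shows that it contains $G^e I$. By Lemma \ref{lem:naot},
\[
    k_c(D) = \max \{\, k \geq 0 \mid c^{r-1} X \in c^k G^e I \,\}.
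\]
In $A[c^{-1}]$ the element $G$ is invertible and $G^{-1} X = c^{-1} X$. So the condition reads $c^{r-1-e-k} X \in I$. Since $c$ is not a unit, this forces the exponent to be non-negative. Hence $k_c(D) = r - 1 - e - \delta$, and the formula follows.
\end{proof}

\begin{corollary} \label{cor:type}
Let $K$ be a knot with a diagram of type $(j,n)$. Then $s(K) = j$, and $K$ has both properties stated in Theorem \ref{thm:knots}.
\end{corollary}

\begin{proof}
Take $(R,c) = (F[h],h)$ and use Theorem \ref{thm:known}(3). If $n \neq 0$ in $F$, then $I = A$ and $s(K;F) = j$. If $n = 0$ in $F$, then $I = (G)$ contains $hX$. It does not contain $X$: an equation $X = (f + gX)G$ with $f, g \in F[h]$ would give $f = 0$ and $gh = 1$. So $s(K;F) = j - 2$.

Now take any $(R,c)$ and consider $K \# K$, for which $I = (n,G)^2$. If $n$ is invertible modulo $c$, it is invertible modulo $c^2 = G^2$. Then $I = A$ and $\delta = 0$. Conversely, if $\delta = 0$ then $X \in I \subset nA + c^2 A$. Taking the coefficient of $X$ gives $1 \in nR + c^2 R$.
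\end{proof}

\section{Links from graphs and the knots $K_n$} \label{sec:graphs}

\subsection{Twisted cables}

It is convenient to use the normalization
\[
    \br{D} = t^{-w(D)/2} q^{-3w(D)/2}\, \rC(D),
\]
which does not depend on an orientation. Give diagrams the blackboard framing. The homology of $\br{D}$ is invariant under isotopy of pointed framed links, and a positive kink shifts it by $t^{-1/2} q^{-3/2}$. For a zero-framed unlink of $m$ components, it vanishes above degree $m - 1$. In that degree it is $\ZZ$, in homological degree $0$.

Resolving a crossing gives an exact sequence
\begin{equation} \label{eq:skein}
    0 \to (tq)^{1/2} \br{D_1} \to \br{D} \to (tq)^{-1/2} \br{D_0} \to 0.
\end{equation}
Starting from a tangle, we may repeatedly resolve crossings with these shifts, apply framed isotopies, and trade kinks for shifts, until no crossing is left. We call the resulting list an \emph{expansion}. Its \emph{terms} have the form $t^a q^b T$, where $T$ is a crossingless tangle that may contain closed circles. The \emph{weight} of such a term is $b$ plus the number of closed circles.

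Suppose $D$ contains disjoint tangles with given expansions. Substituting one term for each tangle gives a \emph{term of $D$}. The long exact sequences of \eqref{eq:skein} give the following.

\begin{lemma} \label{lem:terms}
Fix a quantum degree. If no term of $D$ has homology in this degree, then neither does $\br{D}$. If exactly one term does, then $\br{D}$ has the same homology as that term in this degree. \qed
\end{lemma}

Let $\tau$ be the positive braid generator on two strands. Its $0$-resolution is the identity tangle $\id$, and its $1$-resolution is the cup-cap tangle $U$. To expand $\tau^m$, resolve the crossings in order until a $1$-resolution appears. If this happens at the $i$-th crossing, the remaining $m - i$ crossings are negative kinks. So the terms are
\begin{equation} \label{eq:twist}
    t^{m/2 + 1 - i} q^{3m/2 + 1 - 2i}\, U \quad (1 \leq i \leq m),
    \qquad
    (tq)^{-m/2}\, \id.
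\end{equation}
The term with $i = 1$ comes from a subcomplex.

For $N \geq 1$, let $T_m$ be the tangle formed by $m$ parallel strands on a ribbon with $N$ positive full twists, framed by the ribbon. As a diagram, it is the $N$-th power of the positive full twist braid, with $N$ positive kinks on each strand. Let $Z = \tau_2 \tau_1 \tau_3 \tau_2$ be the braid that crosses one pair of strands over another. We always draw $T_4$ in the form
\begin{equation} \label{eq:T4}
    T_4 = (T_2 \otimes T_2)\, Z^{2N},
\end{equation}
where $\otimes$ places tangles side by side.

Four parallel strands can be capped off without crossings in two ways (Figure \ref{fig:local}):
\[
    \capp = (12)(34), \qquad \capn = (14)(23).
\]
We say a term of $T_m$ is \emph{cut} if none of its arcs joins the two ends of the tangle. A cut term of $T_4$ consists of a cap $\capp$ or $\capn$ at each end, together with closed circles.

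\begin{proposition} \label{prop:twist}
The tangles $T_2$ and $T_4$ have expansions with the following properties.
\begin{enumerate}
    \item Every term that is not cut has weight at most $1 - 4N$.
    \item One cut term of $T_2$, called \emph{principal}, is $q^{-1} U$. The other cut terms have weight less than $-1$.
    \item One cut term of $T_4$, called \emph{principal}, is $q^{-2}\, U \otimes U$. The other cut terms have weight at most $-2$, and equality is possible only if both caps are $\capn$.
\end{enumerate}
The principal terms arise by $1$-resolving the first braid crossing of each copy of $T_2$.
\end{proposition}

The proof is a count of circles, given in Appendix \ref{sec:appendix}. Note that all weights are negative, and that both caps of the principal term of $T_4$ are $\capp$.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.4, thick]
    \begin{scope}
        \draw (1,-1) -- (1,0) arc (180:0:0.5) -- (2,-1);
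        \draw (3,-1) -- (3,0) arc (180:0:0.5) -- (4,-1);
        \foreach \i in {1,2,3,4} \node at (\i,-1.6) {\scriptsize $\i$};
        \node at (2.5,-4) {$\capp$};
    \end{scope}
    \begin{scope}[xshift=6cm]
        \draw (1,-1) -- (1,0) arc (180:0:1.5) -- (4,-1);
        \draw (2,-1) -- (2,0) arc (180:0:0.5) -- (3,-1);
        \foreach \i in {1,2,3,4} \node at (\i,-1.6) {\scriptsize $\i$};
        \node at (2.5,-4) {$\capn$};
    \end{scope}
    \begin{scope}[xshift=12cm]
        \draw (1,-1) -- (1,0) arc (180:0:1) -- (3,-1);
        \draw[white, line width=4pt] (2,0) arc (180:0:1);
        \draw (2,-1) -- (2,0) arc (180:0:1) -- (4,-1);
        \foreach \i in {1,2,3,4} \node at (\i,-1.6) {\scriptsize $\i$};
        \node at (2.5,-4) {crossed cap};
    \end{scope}
    \begin{scope}[xshift=23cm]
        \foreach \ang in {0,90,180,270}
            \draw[rotate=\ang, rounded corners] (3,1.5) -- (1.5,1.5) -- (1.5,3);
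        \draw (-0.5,-3) -- (-0.5,3) (0.5,-3) -- (0.5,3);
        \draw[white, line width=4pt] (-1,-0.5) -- (1,-0.5) (-1,0.5) -- (1,0.5);
        \draw (-3,-0.5) -- (3,-0.5) (-3,0.5) -- (3,0.5);
        \node at (0,-4) {junction};
    \end{scope}
\end{tikzpicture}
\caption{The local pieces of the diagram.}
\label{fig:local}
\end{figure}

\subsection{The diagram of a graph}

Let $\Gamma$ be a finite simple graph with vertex set $V \neq \emptyset$. A subset of $V$ is \emph{independent} if it spans no edge. The independent sets form the \emph{independence complex} $\Ind(\Gamma)$.

Choose oriented arcs $\gamma_v$ $(v \in V)$ in the plane, in general position, such that $\gamma_v$ meets $\gamma_{v'}$ whenever $vv'$ is an edge. For each edge choose one such intersection point, and call it a \emph{junction}. Other double points are allowed. The junctions and the ends of the arcs are called \emph{nodes}. They divide the arcs into \emph{segments}. Put
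\[
    \chi = \#\{\text{nodes}\} - \#\{\text{segments}\}.
\]

\begin{definition}
Replace each $\gamma_v$ by a cable of four parallel strands, numbered from left to right. We call strands $1, 4$ \emph{outer} and strands $2, 3$ \emph{inner}. Complete these cables to a link diagram $D$ as follows.
\begin{enumerate}
    \item At a double point that is not a junction, one cable passes over the other.
    \item At a junction, the outer strands turn the four corners, and one pair of inner strands passes over the other pair (Figure \ref{fig:local}).
    \item On each segment, insert a box containing $T_4$.
    \item At the initial end of $\gamma_v$, place the cap $\capp$.
    \item At the terminal end of $\gamma_v$, place the cap $(13)(24)$ with a single crossing, whose $0$-resolution is $\capp$ and whose $1$-resolution is $\capn$. We call this crossing $v$.
\end{enumerate}
The marked point lies on an outer strand, next to one of the initial ends.
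\end{definition}

For $S \subset V$, let $D_S$ be obtained by $0$-resolving the crossings in $S$ and $1$-resolving those in $V \setminus S$. We call the arcs $\gamma_v$ with $v \in S$ \emph{active}. For $v \in S$, let $D_{S,v}$ be defined like $D_S$, except that the crossing $v$ is left unresolved.

Geometrically, $D_\emptyset$ bounds a surface made of highly twisted bands, one disc being placed at each node. If $S$ is independent, $D_S$ bounds the same surface slit along the active arcs.

On an inactive arc, the inner strands form a narrow finger with a free tip at the terminal end. Inside each box the finger lies in the ribbon. Elsewhere, its two sides always pass together over or under any strand they meet. So a framed isotopy pulls the finger back to the initial end. Only the two outer strands remain, with $T_2$ in each box and a single cap at each end. Let $D'_S$ and $D'_{S,v}$ be the diagrams obtained by doing this on all inactive arcs.

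We now fix $N$. Outside the boxes, $D'_S$ and $D'_{S,v}$ do not depend on $N$. Filling their boxes with crossingless tangles without closed circles gives finitely many diagrams. Let $q_{\max}$ be the largest degree of a generator in their complexes $\br{-}$. Choose $N$ so that
\[
    q_{\max} + 1 - 4N < \chi - 2.
\]
By Proposition \ref{prop:twist} we then have:
\begin{equation} \label{eq:uncut}
    \parbox{0.8\textwidth}{\itshape A term of $D'_S$ or $D'_{S,v}$ in which some box is not cut has no homology in degrees $\geq \chi - 2$.}
\end{equation}

\subsection{Homology in the top degree}

Put $q_S = \chi + |S| - 1$.

\begin{lemma} \label{lem:vertex}
The complex $\br{D_S}$ has no homology above degree $q_S$. If $S$ is not independent, it has none in degree $q_S$ either. If $S$ is independent, its homology in degree $q_S$ is $\ZZ$, in homological degree $0$. In that case the only term of $D'_S$ with homology in degree $q_S$ is the one that is principal in every box.
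\end{lemma}

\begin{proof}
By \eqref{eq:uncut}, we need only consider terms of $D'_S$ in which every box is cut. In such a term, pull each capped half of a segment back to its node. This removes all crossings at double points other than junctions. Apart from the closed circles counted in the weights, the diagram becomes a split union of one piece for each node.

We list these pieces. At a node, each active arc is closed by two caps, one on either side. At an end of the arc, one of the two is the end cap $\capp$. We say the arc is \emph{mixed} at the node if its two caps differ.
\begin{itemize}
    \item If no active arc passes through the node, the piece is one circle.
    \item If one does, the piece consists of four parallel strands closed by two caps. It is one circle if the arc is mixed, and two circles otherwise.
    \item Suppose two do, and one of them has a cap $\capn$. If its other cap is also $\capn$, its inner strands form a circle that can be pulled away. If its other cap is $\capp$, they form a finger that can be pulled back. In both cases what remains is the piece of the previous item. So we obtain a zero-framed unlink with $3 - \mu$ components, where $\mu$ is the number of mixed arcs.
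    \item Suppose two do, and all four caps are $\capp$. Then each corner arc closes up a kink at the nearest crossing. The piece is one circle with two positive and two negative kinks.
\end{itemize}
Thus the piece at a node with $a$ active arcs is a zero-framed unlink with at most $1 + a$ components.

A box has weight at most $-1$ on an inactive arc, and at most $-2$ on an active arc. Each arc has one more node than it has segments. So the homology of the term vanishes above degree
\begin{equation} \label{eq:count}
    \sum_{\text{boxes}} \text{weight} + \sum_{\text{nodes}} \#\text{components} - 1
    \ \leq\ \chi + |S| - 1 = q_S.
\end{equation}

Suppose equality holds. Then no active arc is mixed at any node, and by Proposition \ref{prop:twist}(3) the two caps in each of its boxes agree. An active arc begins with $\capp$, so all its caps are $\capp$. By Proposition \ref{prop:twist}, every box is then principal. If two active arcs shared a junction, its piece would have one component rather than three. So $S$ is independent.

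Conversely, if $S$ is independent, the principal term attains equality in \eqref{eq:count} and has no homological shift. Now apply Lemma \ref{lem:terms}.
\end{proof}

\begin{lemma} \label{lem:edge}
Let $S$ be independent and $v \in S$. The saddle map $\br{D_S} \to q\br{D_{S \setminus v}}$ induces an isomorphism on homology in degree $q_S$.
\end{lemma}

\begin{proof}
By \eqref{eq:skein}, it suffices to show that $\br{D'_{S,v}}$ has no homology in degree $q_S - \frac12$. Expand only the boxes that do not lie on $\gamma_v$. A term in which one of them is not cut has no homology in this degree. Indeed, we may expand the remaining boxes and use \eqref{eq:uncut}.

In any other term, pull back the capped half-segments as before. We obtain the pieces at the nodes off $\gamma_v$, and one more piece along $\gamma_v$. All neighbors of $v$ are inactive. So this piece is a twisted cable of four strands, closed by $\capp$ at one end and by the crossed cap at the other. Rotating the cap $\capp$ removes the twists and leaves an unknot with one positive kink.

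In the bound \eqref{eq:count}, the nodes and boxes on $\gamma_v$ contributed $2$ in total. They are now replaced by one component with shift $q^{-3/2}$, which contributes $-\frac12$. So the term has no homology above degree $q_S - \frac52$.
\end{proof}

For $W \subset V$, let $\Gamma[W]$ be the induced subgraph. Let $D(W)$ be obtained from $D$ by $1$-resolving the crossings in $V \setminus W$.

\begin{proposition} \label{prop:top}
The complex $\br{D(W)}$ has no homology above degree $\chi - 1 + |W|/2$. In that degree, its homology in homological degree $|W|/2 - 1 - i$ is $\rH_i(\Ind(\Gamma[W]);\ZZ)$.
\end{proposition}

\begin{proof}
The complex $\br{D(W)}$ is the total complex of a commutative cube, whose vertices are
\[
    (tq)^{|W|/2 - |S|} \br{D_S} \qquad (S \subset W)
\]
and whose edges are the saddle maps. The shift moves each $q_S$ to the same degree $\chi - 1 + |W|/2$. The vanishing statement follows from Lemma \ref{lem:vertex}.

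In this degree, filter the complex by $|S|$. By Lemma \ref{lem:vertex}, the first page of the spectral sequence has one copy of $\ZZ$ for each independent $S \subset W$, in homological degree $|W|/2 - |S|$. Choose a generator $g_\emptyset$ of the copy for $S = \emptyset$. By Lemma \ref{lem:edge}, each of the other copies has a unique generator $g_S$ that the composite of the saddle maps sends to $g_\emptyset$. Every edge then sends $g_S$ to $g_{S \setminus v}$.

Hence, up to the signs of the basis elements, the first page is the augmented simplicial chain complex of $\Ind(\Gamma[W])$. Each homological degree meets only one filtration level, so there are no further differentials or extension problems.
\end{proof}

We call this degree the \emph{top degree} of $D(W)$.

\subsection{Lee's functional in the top degree}

Suppose that we are given a subset $\sigma \subset V$ with the following property.

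\begin{condition} \label{cond:odd}
The set $\sigma$ is independent, and every vertex outside $\sigma$ has an odd number of neighbors in $\sigma$.
\end{condition}

In this case we choose the arcs with more care. For $v \notin \sigma$, the arc $\gamma_v$ first passes through its junctions with the neighbors outside $\sigma$. At its remaining junctions it crosses the arcs $\gamma_x$ $(x \in \sigma)$ alternately from their left to their right and from their right to their left, starting from the left. Such arcs exist: draw a small cross for each edge, direct its two strokes as required, and join the strokes belonging to each vertex in the required order.

Orient the four strands of each segment as follows, where $+$ means the direction of the arc.
\begin{center}
\begin{tabular}{ll}
    on $\gamma_x$ with $x \in \sigma$: & $(-,+,+,-)$\\
    on $\gamma_v$ with $v \notin \sigma$, after an even number of junctions with $\sigma$: & $(-,+,-,+)$\\
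    on $\gamma_v$ with $v \notin \sigma$, after an odd number of junctions with $\sigma$: & $(+,+,-,-)$
\end{tabular}
\end{center}

\begin{lemma} \label{lem:orientation}
This defines an orientation of $D$. The crossings in $\sigma$ are positive, and those in $V \setminus \sigma$ are negative.
\end{lemma}

\begin{proof}
The boxes do not permute the strands, and the inner strands keep their directions along each arc. In the second row, the outer strands run counterclockwise around the band between them. In the third row they run clockwise. In the first row, the left outer strand runs counterclockwise and the right one clockwise.

At a junction of two arcs outside $\sigma$, all four segments belong to the second row. At a junction of $\gamma_v$ with $\gamma_x$, where $x \in \sigma$, the segment of $\gamma_v$ on the left of $\gamma_x$ belongs to the second row, and the one on the right to the third. So the directions match around all corners.

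The first two rows are compatible with the initial cap $\capp$. By Condition \ref{cond:odd}, every terminal segment belongs to the first or the third row, and both are compatible with $(13)(24)$. The orientation preserving resolution of the crossed cap is $\capp$ for the first row and $\capn$ for the third.
\end{proof}

In particular, $D_\sigma$ and all $D(W)$ with $\sigma \subset W$ inherit orientations.

\begin{proposition} \label{prop:coefficient}
Let $\sigma \subset W \subset V$. Under the isomorphism of Proposition \ref{prop:top}, the map $\ell_{D(W)}$ sends the class of a simplicial cycle to the coefficient of the simplex $\sigma$ in it, up to an overall sign.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:orientation}, the map $\ell_{D(W)}$ vanishes on all vertices of the cube except $S = \sigma$, where it equals $\ell_{D_\sigma}$. Take a simplicial cycle $\sum a_S g_S$, with $|S| = |\sigma|$. The corresponding class has a representative whose component at each such $S$ is a cycle representing $a_S g_S$; its other components lie at smaller sets. So the value of $\ell_{D(W)}$ on it is $a_\sigma\, \ell_{D_\sigma}(g_\sigma)$. It remains to prove that $\ell_{D_\sigma}(g_\sigma) = \pm 1$.

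By Lemma \ref{lem:invariance}, we may work with $D'_\sigma$. In each copy of $T_2$, including the two copies in \eqref{eq:T4}, the two strands have opposite directions. So the $1$-resolution of its first braid crossing preserves the orientation. Performing all these resolutions gives an oriented diagram $O$ of an unlink, with the same Seifert circles as $D'_\sigma$.

Up to a shift, $\rC(O)$ is a subcomplex of $\rC(D'_\sigma)$, and $\ell_{D'_\sigma}$ restricts to $\ell_O$. This subcomplex is the principal term. By Lemma \ref{lem:vertex}, its inclusion sends a generator of the top degree homology to $\pm g_\sigma$. For a crossingless diagram of the unlink, that homology is generated by $1$, and $\ell(1) = 1$. Another application of Lemma \ref{lem:invariance} finishes the proof.
\end{proof}

\subsection{From links to knots}

A highly twisted band joins two components without disturbing the top degree.

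\begin{lemma} \label{lem:band}
Let $D$ be any oriented diagram with at least two components, and suppose that $\rH^{*,q}(D) = 0$ for $q > j$. Then there are an oriented diagram $D^\flat$ with one component fewer and a map $\iota \colon \rH(D) \to \rH(D^\flat)$ of bidegree $(0,-1)$, such that:
\begin{enumerate}
    \item $\iota \colon \rH^{*,q}(D) \to \rH^{*,q-1}(D^\flat)$ is an isomorphism for $q \geq j$;
    \item $\ell_{D^\flat} \circ \iota = \pm \ell_D$.
\end{enumerate}
In particular, if $D$ has type $(j,n)$ then $D^\flat$ has type $(j-1,n)$.
\end{lemma}

\begin{proof}
Choose two arcs on different components that border a common region. Regard them as a tangle $U$, and let $D^\flat$ be obtained by replacing it with $\tau^m$. For one parity of $m$, the orientation extends over $\tau^m$. Its two strands then have opposite directions, so the $m$ new crossings are negative.

The $1$-resolution of the first new crossing is $D$ with $m - 1$ kinks, and it has the same Seifert circles as $D^\flat$. The inclusion of this subcomplex, together with Lemma \ref{lem:invariance}, gives $\iota$ and proves (2).

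We have $w(D^\flat) = w(D) - m$. By \eqref{eq:twist}, the subcomplex has the homology of $q^{-1}\rC(D)$. Ignoring homological shifts, the terms of the quotient are $q^{1-2i}\rC(D)$ for $2 \leq i \leq m$, and $q^{-2m}$ times a complex independent of $m$. For large $m$, none of these has homology in degrees $\geq j - 1$. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realization}]
For empty $\Delta$ take the unknot. Otherwise, the barycentric subdivision of $\Delta$ is a flag complex: its simplices are exactly the cliques of its $1$-skeleton. So it equals $\Ind(\Gamma)$, where $\Gamma$ is the complement of that $1$-skeleton.

Orient the diagram of $\Gamma$ arbitrarily. Apply Proposition \ref{prop:top}, and then Lemma \ref{lem:band} repeatedly. We obtain a knot $K$ and an integer $j$ such that $\rH(K)$ vanishes above degree $j$ and has the required form in degree $j$.

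The reduced Khovanov complex is $\rC/h\rC$. Since $h$ has degree $-2$, it has the same homology as $\rC$ in degrees $\geq j$. The unreduced Khovanov complex is an extension of two copies of it, shifted by $q$ and $q^{-1}$. So the theorem holds with $b = j + 1$. For the last statement, take $\Delta$ to be a Moore space.
\end{proof}

\subsection{The knots $K_n$ and coincidence with $s$}

Fix $n \geq 2$. Attach a disc to the boundary of a triangle by a map of degree $n$. Triangulate the result without subdividing the three edges, for instance by coning off the $3n$-gon in the simplicial mapping cylinder of the $n$-fold covering. Let $M_n$ be the barycentric subdivision. It is a flag complex, and the three edges become a hexagon $P$ that is a full subcomplex. Name the vertices of $P$ in cyclic order
\[
    z_1,\ z'_1,\ z_2,\ z'_2,\ z_3,\ z'_3.
\]

Add three vertices $x_1, x_2, x_3$. Join them to each other, and join $x_i$ to $z_k$ and $z'_k$ for all $k \neq i$. Let $\Delta_n$ be the resulting flag complex, and put $\sigma = \{x_1, x_2, x_3\}$. Finally, add a vertex $y$ joined only to the six vertices of $P$, and let $\Delta^+_n$ be the resulting flag complex.

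\begin{lemma} \label{lem:complex}
The reduced homology of $\Delta_n$ is $\ZZ$, in dimension $2$, and it is generated by a cycle in which $\sigma$ has coefficient $n$. The complex $\Delta^+_n$ has a $2$-cycle in which $\sigma$ has coefficient $1$.
\end{lemma}

\begin{proof}
Take indices modulo $3$. The maximal simplices of $\Delta_n$ that meet $\sigma$ are
\[
    \sigma, \qquad \{z_i, z'_i, x_{i+1}, x_{i+2}\}, \qquad \{z'_i, z_{i+1}, x_{i+2}\}.
\]
The edge $\{z'_i, x_{i+1}\}$ lies in only one maximal simplex. Collapsing from it replaces the $i$-th tetrahedron by the triangles $\{z_i, z'_i, x_{i+2}\}$ and $\{z_i, x_{i+1}, x_{i+2}\}$. After the three collapses, the ten triangles meeting $\sigma$ form a disc $B$ with boundary $P$.

So $\Delta_n$ collapses to $M_n \cup_P B$. This is a circle with two $2$-cells, attached with degrees $n$ and $1$. Its reduced homology is generated by $n$ times the cell $B$ minus the other cell. In $\Delta^+_n$, the disc $B$ and the cone on $P$ with apex $y$ form a $2$-sphere.
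\end{proof}

\begin{proposition} \label{prop:existence}
For every $n \geq 2$ there is a knot diagram of type $(j,n)$ for some $j$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the complement of the $1$-skeleton of $\Delta^+_n$, and put $W = V \setminus \{y\}$. Then
\[
    \Ind(\Gamma) = \Delta^+_n, \qquad \Ind(\Gamma[W]) = \Delta_n.
\]
In $\Gamma$, the vertices $z_i$ and $z'_i$ have exactly one neighbor in $\sigma$, namely $x_i$. Every other vertex outside $\sigma$ has three. So Condition \ref{cond:odd} holds.

By Propositions \ref{prop:top} and \ref{prop:coefficient} and Lemma \ref{lem:complex}, the diagram $D(W)$ satisfies (T1) and (T2), with $j$ its top degree. For the same reasons, $D = D(V)$ has a class $\zeta$ in its top degree with $\ell_D(\zeta) = 1$.

To prove (T3), recall that $D(W)$ is the $1$-resolution of $D$ at the crossing $y$. In each state of $D(W)$, let $X'$ and $X''$ be the variables of the circles through the two arcs of this resolution. Define
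\[
    \phi \colon \br{D} \to (tq)^{1/2} \br{D(W)}
\]
to be zero on the $0$-resolution of $y$, and multiplication by $X' - X''$ on the $1$-resolution.

This is a chain map of degree $-2$, because $X' - X''$ annihilates the image of the saddle at $y$. Indeed, $X' = X''$ after a merge, and $(X' - X'')(X' + X'' - h) = 0$ after a split. The two arcs lie on Seifert circles of different colors, so $\ell_{D(W)} \circ \phi = \pm \ell_D$. By Proposition \ref{prop:top}, the source and the target of $\phi$ have the same top degree. Hence $\pm\phi(\zeta)$ is the class required by (T3).

Finally, apply Lemma \ref{lem:band} until only one component is left.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knots}]
Let $K_n$ be the knot of Proposition \ref{prop:existence}, and apply Corollary \ref{cor:type}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
If $R/cR$ is not a $\QQ$-algebra, then some prime $p$ is not invertible in it. By Theorem \ref{thm:knots}, the invariants $\s_c$ and $s$ differ on $K_p \# K_p$.

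Conversely, suppose that $R/cR$ is a $\QQ$-algebra. It is non-zero, so $R$ has characteristic zero. Put $R' = R \otimes \QQ$. Let $D$ be any knot diagram and put $M = H_c(D;R)_f$, so that $H_c(D;R')_f = M \otimes \QQ$. Non-zero integers are invertible in each $R/c^k R$. Therefore $M/c^k M$ does not change when tensored with $\QQ$. So $k_c(D)$ is the same over $R$ and over $R'$. Also $R'/cR' = R/cR$, so $c$ is still a non-unit.

As a graded complex, $C_h(D;\QQ[h])$ is a direct sum of copies of $\QQ[h]$ and of two-term complexes whose differential is a power of $h$. After the substitution $h \mapsto c$, the latter have only torsion homology. Hence
\[
    H_c(D;R')_f = H_h(D;\QQ[h])_f \otimes_{\QQ[h]} R'.
\]
Over $\QQ[h]$, write $[\alpha(D)] = h^k \zeta$ with $k = k_h(D)$. The class $\zeta$ is homogeneous and not divisible by $h$. So one of its coordinates in a homogeneous basis is a non-zero rational number. It follows that $k_c(D) = k$, and $\s_c = s$ by Theorem \ref{thm:known}(3).
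\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:independence}]
The decomposition of $C_h(D;\QQ[h])$ used above involves finitely many denominators. So $s(K;\FF_p) = s(K)$ for almost all $p$, and the map takes values in the direct sum. The right-handed trefoil is sent to the generator of the first summand. By Theorem \ref{thm:knots}, the knot $K_p$ has coordinate $-1$ at $p$ and $0$ at all other primes. This proves surjectivity.

Now let $K$ be any knot. Borodzik and Feller proved that every knot is topologically concordant to a strongly quasipositive knot \cite[Theorem 1]{BF}. So there is a strongly quasipositive knot $J$ such that $K \# J$ is topologically slice. Every slice-torus invariant, normalized like $s$, equals twice the genus on strongly quasipositive knots \cite{Liv}. This applies to all $s(-;F)$, so adding $J$ changes only the first coordinate.

The untwisted positive Whitehead double of the right-handed trefoil is strongly quasipositive of genus one \cite{Rud}, and it is topologically slice \cite{FQ}. Adding a multiple of it restores the first coordinate.
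\end{proof}

\section{Further remarks and questions} \label{sec:further}

\bulsubsection{Prime powers}

Two knots are \emph{locally equivalent} if there are bigrading preserving chain maps in both directions between their reduced complexes that become homotopy equivalences after inverting $h$. This relation defines a homomorphism from $\mathcal{C}$ to Lewark's group $\mathcal{G}$ \cite{Lew, DLS}. Assuming a conjecture about Whitehead doubles, Lewark obtained knots that are linearly independent in $\mathcal{G}$ although their Rasmussen invariants agree \cite{Lew}. The knots $K_n$ give an unconditional result of this kind.

\begin{proposition}
The knots $K_n$, where $n$ runs over the prime powers, are linearly independent in $\mathcal{G}$. The image of $\mathcal{C}$ in $\mathcal{G}$ contains a subgroup of infinite rank on which all Rasmussen invariants vanish.
\end{proposition}

\begin{proof}
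The image of $\rH(K)$ in $h^{-1}\rH(K) \cong \ZZ[h^{\pm 1}]$ is an invariant of local equivalence. For $K = K_{n_1} \# \cdots \# K_{n_m}$, the proof of Proposition \ref{prop:formula} shows that this image is a power of $h$ times the ideal $\prod_i (n_i,h)$.

Suppose that the $n_i$ are prime powers, and localize at a prime $p$. The coefficients of $h^k$ in this ideal are the multiples of the product of those $n_i$ that are powers of $p$, with the $k$ largest omitted. So the image determines the $n_i$ with their multiplicities. This proves the independence.

For a fixed $p$, the knots $K_{p^a}$ span a subgroup of infinite rank. By Theorem \ref{thm:knots}, the Rasmussen invariants map it to a group of rank at most two.
\end{proof}

\bulsubsection{Mixed characteristic}

Theorem \ref{thm:classification} compares $\s_c$ with the rational invariant. Sano and Sato ask whether their reduced version of $\s_c$ can be independent of the Rasmussen invariants over all fields \cite{SS}. Our examples do not settle this. A natural approach is to realize other ideals in Lemma \ref{lem:ideal}.

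\begin{question}
Which ideals of $\ZZ[h]$ occur, up to a power of $h$, as $\lambda_D(\rH(D))$ for a knot diagram $D$? Does $(p,h^2)$ occur for every prime $p$?
\end{question}

\bulsubsection{Smaller examples}

The knots $K_n$ have very many crossings, and we have made no attempt to reduce their number. The calculations of \cite{Sch, LZ2} suggest that twisted Whitehead doubles of torus knots should also detect every prime. Our method does not apply to those knots.

\begin{question}
For every prime $p$, is there a knot $K$ of genus one with $s(K;\FF_p) \neq s(K)$?
\end{question}

\appendix

\section{Proof of Proposition \ref{prop:twist}} \label{sec:appendix}

\bulsubsection{Two strands}

The tangle $T_2$ is $\tau^{2N}$ with $2N$ positive kinks. The kinks contribute $t^{-N} q^{-3N}$. By \eqref{eq:twist}, the terms are
\[
    t^{1-i} q^{1-2i}\, U \quad (1 \leq i \leq 2N),
    \qquad
    t^{-2N} q^{-4N}\, \id.
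\]
This proves the claims about $T_2$. The principal term is the one with $i = 1$.

\bulsubsection{Four strands}

Expand both copies of $T_2$ in \eqref{eq:T4}. If at least one of them is replaced by $U$, we can pull its cap through $Z^{2N}$ by second Reidemeister moves. This removes all crossings.

If both copies are replaced by $U$, we obtain $U \otimes U$ with weight $2 - 2i - 2i'$. For $i = i' = 1$ this is the principal term, and otherwise the weight is less than $-2$. If exactly one copy is replaced by $U$, the term is not cut and has weight at most $-1 - 4N$.

It remains to expand $t^{-4N} q^{-8N} Z^{2N}$, which we do by resolving all of its $8N$ crossings. Let $u$ be a state with $z$ $0$-resolutions and $o$ closed circles. Its weight is
\[
    -8N + (4N - z) + o = o - z - 4N.
\]
We compare $u$ with the state $u_1$ in which every crossing is $1$-resolved. For a single $Z$, this state consists of a cap $\capn$ at each end. So for $Z^{2N}$ it consists of a cap $\capn$ at each end and $4N - 2$ closed circles, two between each pair of consecutive copies of $Z$.

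\medskip
\noindent\textit{Case 1: the state $u$ is cut.}
Let $\nu \in \{0,1,2\}$ be the number of its caps that equal $\capp$. Close each end of the tangle by the reflection of the cap of $u$ at that end. Then $u$ has $o + 4$ circles, and $u_1$ has $4N + 2 - \nu$. Changing one resolution changes the number of circles by one, so
\[
    o + 4 \leq 4N + 2 - \nu + z.
\]
The weight is therefore at most $-2 - \nu$, as required.

\medskip
\noindent\textit{Case 2: the state $u$ is not cut.}
Close both ends by $\capn$. Then $u_1$ has $4N + 2$ circles, two on each of the levels $0, 1, \dots, 2N$. A crossing of the $i$-th copy of $Z$ touches only circles on the levels $i - 1$ and $i$.

Form a graph whose vertices are these circles and whose edges are the $z$ crossings at which $u$ differs from $u_1$. Each circle of $u$ is made of arcs from a single component of this graph. Since $u$ is not cut, some component meets both level $0$ and level $2N$. So a spanning forest of the graph has $f \geq 2N$ edges.

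Pass from $u_1$ to $u$ by changing the resolutions at the edges of the forest first. Each of these $f$ changes merges two circles. Each of the remaining $z - f$ changes adds at most one circle. The closure of $u$ has at least $o + 1$ circles, so
\[
    o + 1 \leq 4N + 2 - f + (z - f) \leq z + 2.
\]
The weight is therefore at most $1 - 4N$. \qed

\end{document}
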